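# Only finitely many vector bundles of each rank have a round soul

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge3$. We prove that only finitely many vector bundles of a given rank over $S^n$ are normal bundles of a round soul in a complete manifold of nonnegative sectional curvature. Nothing else is assumed about the ambient metric. In particular, the converse of the soul theorem fails for the round sphere, regarded as a Riemannian manifold, in every even dimension $n\ge 4$.

## 1. Introduction

A complete open manifold with $\sec\ge0$ is diffeomorphic to the normal bundle of a compact totally geodesic submanifold, its soul [CG]. Cheeger and Gromoll asked which bundles arise in this way, in particular over spheres. The strongest previous results are of three kinds.

* **Constructions.** Grove and Ziller [GZ] realized all bundles over $S^4$ and $S^5$. Rigas [R] realized every stable class over every sphere; homogeneous bundles achieve this with a round soul. See [GA, S] for other bases.
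* **Obstructions.** Those of Özaydin–Walschap [OW] and Belegradek–Kapovitch [BK1] require an infinite fundamental group.
* **Finiteness.** The theorems of Guijarro–Walschap [GW], Tapp [T2] and Belegradek–Kapovitch [BK2] require control of the ambient metric, such as an upper curvature bound or a lower volume bound. They do not exclude realizing every bundle with sufficiently thin fibers.

Tapp [T1] found a differential inequality that holds along every soul. In [T3] he used it to obtain rigidity along one geodesic of an odd-dimensional soul. We show that it restricts the topology of the normal bundle.

**Theorem A.** *Let $n\ge3$ and $k\ge1$. Only finitely many isomorphism classes of rank $k$ vector bundles over $S^n$ occur as the normal bundle of a soul isometric to a round sphere.*

The group $\pi_{n-1}(SO(k))$ is infinite when $k=n$ is even, and when $4\mid n$ and $k>n/2$. This gives:

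**Corollary B.** *Let $n\ge4$. Suppose that $k=n$ is even, or that $4\mid n$ and $k>n/2$. Then infinitely many rank $k$ bundles over $S^n$ are not the normal bundle of a round soul.*

We also obtain an a priori estimate.

**Theorem C.** *Suppose the soul is the unit sphere $S^n$, $n\geq3$, and the normal holonomy is irreducible. If the normal bundle admits no complex structure, for instance if its rank $k$ is odd, then its curvature satisfies $|R|\le C(n,k)$.*

To my knowledge, Corollary B gives the first bundles that cannot occur over a prescribed simply connected soul, with no hypothesis on the ambient metric. Theorem A fails for $n=2$, by the homogeneous plane bundles. It fails if the rank is not fixed, by the stable constructions, and it fails for arbitrary metrics on $S^4$, by [GZ]. We do not settle the version of the Cheeger–Gromoll question in which the metric on the soul is free.

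**Outline.** The normal curvature is unbounded in general. Quotients $(S^n\times\mathbb R^2\times\mathbb R)/\mathbb R$ have normal curvature $d\xi^\flat$ for arbitrarily large Killing fields $\xi$ (compare [GT]). Sections 3–5 show that, away from a set of codimension two, all unbounded curvature is a direct sum of such terms. Section 6 shows that two essentially different terms force reducible holonomy. Section 7 treats the remaining case, where the large curvature is a multiple of a complex structure.

The use of multivalued limits is inspired by Almgren's theory [DS] and by Taubes [Ta]. The identity in Section 3 is of Gallot–Meyer type [GM], and Lemma 4.4 is a Landau level estimate.

## 2. The soul inequality on great circles

Let $S\subset\mathbb R^{n+1}$ be the unit sphere, $n\ge3$. A *circle* is a great circle $\gamma(t)=x\cos t+X\sin t$. Its normal space is the fixed subspace $\{x,X\}^\perp$. Primes denote covariant derivatives, and $\|\cdot\|$ is the $L^2$ norm over one period. Tensors carry the full Hilbert–Schmidt norm.

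Let $E\to S$ be a Euclidean bundle with a metric connection of curvature $R$. For a parallel bivector $U=V\wedge W$ along a geodesic, put $f_U=\langle R(\gamma',\cdot)V,W\rangle$. Call $E$ *admissible* if there is a smooth field $\kappa$ of quadratic forms on $\Lambda^2E$ such that, for all such $U$,
$$|f_U'|^2\le |f_U|^2+\kappa(U)''.\tag{2.1}$$
For a soul isometric to $S$, Tapp's inequality [T1, Theorem A] is exactly (2.1), with $\kappa(V\wedge W)$ equal to $2/3$ of the unnormalized ambient sectional curvature. This is the only fact about souls that we use. Parallel subbundles of admissible bundles are admissible.

Put $H=-iR$, a 2-form with values in the Hermitian endomorphisms of $E\otimes\mathbb C$. Along a circle put $f=H(\gamma',\cdot)$ and $Q(u)=\|u\|^2-\|u'\|^2$. Let $\sigma$ be a periodic parallel orthogonal involution of $E|_\gamma$. Then
$$Q(f)\ge0,\qquad Q(f-\sigma f\sigma)\ge0.\tag{2.2}$$
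To see this, sum (2.1) over all pairs from an orthonormal basis, or over all pairs from bases of the two eigenspaces. The summed $\kappa$ term is periodic, so its second derivative integrates to zero.

For $T=\pi$ or $2\pi$ and fixed $x$, let $c(X)$ be parallel transport along $\gamma|_{[0,T]}$. In a parallel frame, the standard variation formula reads
$$c^{-1}dc(Y)=\pm\int_0^T\sin t\;R(\gamma',Y)\,dt.\tag{2.3}$$

**Lemma 2.1.** *If an admissible bundle has a parallel orthogonal involution $\sigma\ne\pm1$ over a neighborhood $O$ of a circle, then its holonomy is reducible.*

*Proof.* Call a plane *mixed* if it is spanned by a $(+1)$-eigenvector and a $(-1)$-eigenvector. Over $O$ we have $f_U=0$ for mixed $U$. Hence $\kappa(U)$ is convex and bounded, and therefore constant, along circles contained in $O$. Fix $x$ on the given circle. Circles in $O$ pass through $\pm x$ in an open set of directions, so $(\nabla\kappa)(U)=0$ for mixed $U$ at $\pm x$.

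Suppose $U$ is parallel along a meridian from $x$ to $-x$ and mixed at both ends. Then (2.1) gives $\int_0^\pi|f_U'|^2\le\int_0^\pi|f_U|^2$. Since $f_U$ vanishes near both ends, Wirtinger's inequality and its equality case give $f_U\equiv0$.

Put $\sigma_0=\sigma(x)$ and $\sigma_X=c(X)^{-1}\sigma(-x)c(X)$, with $T=\pi$. The space $E_x$ splits into lines and planes invariant under both involutions. On each plane where they do not commute, both are reflections. Thus $[\sigma_0,\sigma_X]$ is a linear combination of bivectors that are mixed at both ends. By (2.3),
$$d\operatorname{tr}(\sigma_0\sigma_X)=\operatorname{tr}\big([\sigma_0,\sigma_X]\,c^{-1}dc\big)=0.$$
We have $\sigma_X=\sigma_0$ for a meridian in $O$, and hence for all $X$.

Every plane mixed at $x$ is therefore mixed at both ends of every meridian. So $R(\gamma',\cdot)$ commutes with the radially parallel extension of $\sigma_0$. By the Ricci identity this extension is parallel on $S\setminus\{-x\}$, and the lemma follows. ∎

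## 3. Multivalued closed forms

A *Killing form* will mean the restriction to $S$ of a constant 2-form $\lambda$ on $\mathbb R^{n+1}$. We write $|\lambda|$ for the norm of the constant form and $|\lambda|_x$ for the norm of its restriction to $T_xS$. The zero set of a nonzero Killing form is empty or a circle. Along a circle,
$$\lambda^\gamma(t):=\lambda(\gamma',\cdot)=\big(\cos t\,\lambda(X,\cdot)-\sin t\,\lambda(x,\cdot)\big)\big|_{\{x,X\}^\perp}\tag{3.1}$$
satisfies $(\lambda^\gamma)''=-\lambda^\gamma$.

Every local distributional solution of $\nabla_X\omega=X\wedge\beta$ is a Killing form. Indeed, the Ricci identity gives $Y\wedge B_X=X\wedge B_Y$ for $B_X=\nabla_X\beta+\omega(X,\cdot)$. Since $n\ge3$, this forces $B=0$, and then $\omega-x\wedge\beta$ is constant.

Consider a continuous field of unordered $\ell$-tuples of real 2-forms. Near any point it decomposes into *clusters*, one for each distinct value at that point. Call the field *tame* if, for each cluster, the mean $\bar\omega$ is closed and locally $W^{1,2}$, and the spread $\zeta=(\sum|\omega-\bar\omega|^2)^{1/2}$ is locally $W^{1,2}$. Sums run over the values, with multiplicity.

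For a value $\omega$ at $x$, define $\nabla\omega(x)$ to be the Lebesgue value at $x$ of $\nabla\bar\omega$, for the cluster determined by $\omega$ at $x$. This exists for almost every $x$, because each set of fixed multiplicities is covered by countably many cluster neighborhoods. The derivative of any cluster mean is almost everywhere the mean of these derivatives.

**Lemma 3.1.** *Let $Z$ be a finite union of great subspheres of codimension at least two. A bounded tame field on $S\setminus Z$ satisfies*
$$\int_{US}\sum|(\nabla_X\omega)(X,\cdot)|^2\ \ge\ \int_{US}\sum|\omega(X,\cdot)|^2,$$
*where $US$ is the unit tangent bundle. Equality holds only for a fixed tuple of Killing forms.*

*Proof.* For one value put $T_{pqr}=\nabla_p\omega_{qr}$ and $\delta_r=T_{ppr}$, summing repeated indices. Closedness gives $T_{pqr}T_{qpr}=\frac12|T|^2$. The averages over unit $X$ of the two integrands are therefore
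$$\frac{|\delta|^2+\frac32|T|^2}{n(n+2)}\qquad\text{and}\qquad\frac{|\omega|^2}{n}.$$
So we may assume that $\sum|T|^2$ is integrable. Put $V_p=\sum(\omega_{qr}T_{qpr}-\omega_{pr}\delta_r)$. We claim that, as distributions,
$$\operatorname{div}V=\sum\big(\tfrac12|T|^2-|\delta|^2+(n-2)|\omega|^2\big).\tag{3.2}$$

For $\ell=1$ this is the Ricci identity. We use induction on $\ell$ and work locally, so we may assume there is one cluster. Both sides are quadratic, so we may subtract the mean. By induction (3.2) holds on $\{\zeta>0\}$. Multiply a test function by a cutoff in $\zeta$ that rises from $0$ to $1$ on $[s,2s]$. The resulting error is at most $C\int_{s<\zeta<2s}\sum|T||\nabla\zeta|$, which tends to zero with $s$. On $\{\zeta=0\}$ both $\omega$ and $T$ vanish. This proves (3.2).

Since $V\in L^2$ and $Z$ has zero $W^{1,2}$ capacity, the right side of (3.2) has integral zero. Let $T^\circ$ be the trace-free part of $T$, so that $|T|^2=|T^\circ|^2+\frac2{n-1}|\delta|^2$. We obtain
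$$\int\sum\big(|\delta|^2+\tfrac32|T|^2-(n+2)|\omega|^2\big)=\frac{2(n-1)}{n-2}\int\sum|T^\circ|^2 .$$
This proves the inequality.

If equality holds, then $T^\circ=0$. Again use induction, for one cluster on a small ball. Its mean is a Killing form, which we subtract. On a component of $\{\zeta>0\}$ the field is locally, and hence globally, one tuple of Killing forms. The boundary of that component in the ball lies in a circle, and a circle does not disconnect the ball. So the field equals that tuple on the whole ball. Finally, $S\setminus Z$ is connected. ∎

## 4. Comparison with abelian curvature

In this section $C$ is large and $c>0$ is small. They depend only on $n$, $k$ and the constants in the stated hypotheses.

### 4.1. Linear algebra

Fix distinct vectors $\lambda_1,\dots,\lambda_m$ in a Euclidean space, and multiplicities $k_a$ with sum $k$. Consider the orbit
$$\mathcal O=\Big\{\Phi=\sum_a\lambda_a\otimes P_a\Big\},$$
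where the $P_a$ are complementary orthogonal projections of $\mathbb C^k$ of ranks $k_a$. Put $\lambda_{ab}=\lambda_a-\lambda_b$ and $\Delta=\min_{a\ne b}|\lambda_{ab}|$. If $m=1$, conditions involving $\Delta$ are vacuous.

Write $T_{ab}=P_aTP_b$, and let $T^o$ be the sum of the off-diagonal blocks. The normal projection $T\mapsto T^\perp$ at $\Phi$ removes from each $T_{ab}$, $a\neq b$, its component along $\lambda_{ab}$. For any two decompositions,
$$\Big|\sum\lambda_a\otimes P_a-\sum\mu_b\otimes\tilde P_b\Big|^2=\sum_{a,b}|\lambda_a-\mu_b|^2|P_a\tilde P_b|^2.\tag{4.1}$$
For $\Phi,\tilde\Phi\in\mathcal O$ this gives $|P_a-\tilde P_a|\le C|\Phi-\tilde\Phi|/\Delta$. Since $P_a(\Phi-\tilde\Phi)\tilde P_b=\lambda_{ab}\otimes P_a\tilde P_b$, it follows that
$$|(\tilde\Phi-\Phi)^\perp|\le C|\tilde\Phi-\Phi|^2/\Delta.\tag{4.2}$$
Thus $\mathcal O$ has reach at least $2c\Delta$ [F, Theorems 4.8 and 4.18]. Each $h$ within $c\Delta$ of $\mathcal O$ has a unique nearest-point decomposition $h=\Phi+e$ with $e$ normal. The map $h\mapsto\Phi$ is smooth and 2-Lipschitz there.

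Now let $h$ and the $\lambda_a$ depend on $t$. Write $P_a'=[A,P_a]$ with $A$ skew-Hermitian and off-diagonal. Put
$$\Psi=\sum\lambda_a'\otimes P_a,\quad \tau=[A,\Phi],\quad \nu=h'-\Psi=\tau+e',\quad \Lambda=\max_{a\ne b}\frac{|\lambda_{ab}'|}{|\lambda_{ab}|},$$
with $\Lambda=0$ if $m=1$. The vector $\tau$ is tangent to the orbit, and $|A|\le|\tau|/\Delta$. Differentiating $\lambda_{ab}\cdot e_{ab}=0$ gives
$$\lambda_{ab}\cdot(e'-[A,e])_{ab}=-\lambda_{ab}'\cdot e_{ab}.\tag{4.3}$$
So the tangential part of $e'$ is at most $\Lambda|e^o|+2c|\tau|$. Therefore
$$|\tau|+|e'|+\Delta|P_a'|\le C(|\nu|+\Lambda|e^o|).\tag{4.4}$$

Suppose also that $\lambda_a''=-\lambda_a$. Then $\Psi'=-\Phi+[A,\Psi]$, and expanding gives
$$|h|^2-|h'|^2+\langle\Psi,\Phi+2e\rangle'=|e|^2-|\nu|^2+2\langle[A,\Psi],e^o\rangle .\tag{4.5}$$
Here $|[A,\Psi]|\le\Lambda|\tau|$. Identity (4.5) does not require $e$ to be normal. It shows that the large terms drop out of $Q(h)$.

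### 4.2. Estimates for admissible bundles

Let $E$ be admissible, and let $\lambda_a$ be Killing forms with multiplicities $k_a$. We apply §4.1 in two ways.

*At a point.* Let $\varepsilon(x)$ be the distance from $H(x)$ to the orbit defined by the restrictions of the $\lambda_a$ to $T_xS$. Where $\varepsilon\le c\Delta$, write $H=\Phi+e$ and
$$\nu=\nabla H-\sum\nabla\lambda_a\otimes P_a .$$
Estimate (4.4) holds in every direction. By the Bianchi identity, the cyclic sum of $\nu$ vanishes.

*Along a circle.* Let $d(t)\le\varepsilon(\gamma(t))$ be the distance from $f(t)$ to the orbit defined by the $\lambda_a^\gamma(t)$. Let $\Delta_\gamma$ and $\Lambda_\gamma$ be the corresponding quantities. We mark this second nearest-point decomposition with tildes. Finally, put $\Phi_\gamma=\Phi(\gamma',\cdot)$, $e_\gamma=e(\gamma',\cdot)$ and $\nu_\gamma=\nu(\gamma';\gamma',\cdot)$.

**Lemma 4.1.** *Suppose $\Delta_\gamma>0$ along $\gamma$.*

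(a) *If $d\le c\Delta_\gamma$, then $\|d'\|\le C\|(1+\Lambda_\gamma)d\|$.*

(b) *If $\varepsilon\le c\Delta_\gamma$, then $|\tilde\Phi-\Phi_\gamma|\le2|e^o|$ and*
$$\|d'\|+\|\tilde\tau\|\le C(\|d\|+\|\Lambda_\gamma e^o\|),\qquad \|\nu_\gamma\|\le\|d\|+C\|\Lambda_\gamma e^o\|.$$

*Proof.* Integrate (4.5), using $Q(f)\ge0$ and (4.4). This gives
$$\|\tilde\nu\|\le\|d\|+C\|\Lambda_\gamma\tilde e^o\|.$$
Together with (4.4), this proves (a).

For (b), the block-diagonal part of $e_\gamma$ is normal at $\Phi_\gamma$. The Lipschitz bound therefore gives $|\tilde\Phi-\Phi_\gamma|\le2|e^o|$. Then (4.1) gives $|\tilde e^o|\le C|e^o|$ and $|\nu_\gamma-\tilde\nu|\le2\Lambda_\gamma|e^o|$. ∎

We use the following standard fact. The coefficients of a homogeneous polynomial of fixed degree are controlled by its $L^2$ norm on any subset of the unit sphere whose measure is bounded below.

**Lemma 4.2.** *Let $\mathcal X$ be a set of unit vectors at $x$, of measure bounded below, with $\Delta_\gamma(0)>0$ for the corresponding circles. If $u$ is normal at $\Phi(x)$, then*
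$$|u|\le C\sup_{X\in\mathcal X}|u(X,\cdot)^\perp|,$$
*where $\perp$ is taken at $\Phi(X,\cdot)$. If $\varepsilon(x)\le c\Delta_\gamma(0)$ for these circles, then $\varepsilon(x)\le C\sup_{\mathcal X}d(0)$.*

*Proof.* The diagonal blocks are immediate. For the others, let $\lambda\ne0$ and $\omega$ be 2-forms with $\omega(X,\cdot)\wedge\lambda(X,\cdot)=0$ for all $X$. Then $\omega(X,\cdot)=s(X)\lambda(X,\cdot)$ off $\ker\lambda$. Skew-symmetry gives $s(X)=s(Y)$ whenever $\lambda(X,Y)\ne0$, so $\omega$ is a multiple of $\lambda$.

By compactness, the polynomial $X\mapsto\omega(X,\cdot)\wedge\lambda(X,\cdot)$ has norm at least $c|\omega||\lambda|$ when $\omega\perp\lambda$. This proves the first claim. The second follows from $|e_\gamma^\perp|\le d+C|e|^2/\Delta_\gamma$, a consequence of (4.2). ∎

For a ball $B$, put
$$[T]_B^2=\sup_{B_s\subset B}s^{1-n}\int_{B_s}|T|^2 .$$
By Morrey's lemma, $C[\nabla T]_B$ bounds the $C^{1/2}$ seminorm of $|T|$ on the concentric ball of half the radius.

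**Lemma 4.3.** *Let $T$ have the symmetries of $\nu$, including vanishing cyclic sum. Suppose that at each point of $B$ the directions whose circles satisfy $\|T(\gamma';\gamma',\cdot)\|\le M$ have measure bounded below. Then $[T]_B\le CM$.*

*Proof.* If $T(X;X,\cdot)\equiv0$, then $T$ is totally skew and hence zero. So $|T|^2$ is controlled by the integral of $|T(X;X,\cdot)|^2$ over the given directions. Integrate over $B_s$, and use that the circles meeting $B_s$ have measure $O(s^{n-1})$. ∎

**Lemma 4.4.** *On a ball $B$ of radius $r\le1$, suppose that*
$$|\nabla\lambda_{ab}|\le C|\lambda_{ab}|_x/r,\qquad \varepsilon\le c\Delta,\qquad [\nabla P_a]_B\le Cr^{-1/2}.$$
*Let $u$ be an endomorphism-valued 2-form with $|u|+r^{1/2}[\nabla u]_B\le M$. Then at the center of $B$,*
$$|u^o|\le CM(\Delta r^2)^{-\vartheta},\qquad \vartheta=\tfrac1{2n+2}.$$

*Proof.* We may assume $\Delta r^2$ is large. The block $v=u_{ab}$ obeys the same bounds as $u$, up to a constant. Also $|\lambda_{ab}|_x$ is comparable on $B$ to its central value $L$. The Ricci identity gives
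$$[\nabla_p,\nabla_q]v=i(\lambda_{ab})_{pq}\,v+O\big((1+\varepsilon)|v|\big).$$
Pair this with $i\chi^2(\lambda_{ab})_{pq}v/L$, where $\chi$ is a cutoff, and integrate by parts. After absorbing the error we get $L\int\chi^2|v|^2\le CM^2r^{n-2}$.

If $|v|=sM$ at the center, Morrey's lemma gives $|v|\ge sM/2$ on a ball of radius $cs^2r$. Hence $s^{2n+2}\le C/(Lr^2)$. ∎

## 5. Asymptotic models

Fix a sequence $E_j$ of admissible bundles of rank $k$. We pass to subsequences freely and omit the index $j$. Constants may now depend on the sequence and on fixed compact sets, but not on $j$.

A *model* consists of multiplicities $k_1,\dots,k_m$ and sequences of Killing forms $\lambda_a$ such that, for $a\ne b$,
$$N_{ab}=|\lambda_{ab}|\to\infty,\qquad \lambda_{ab}/N_{ab}\to\hat\lambda_{ab}.$$
Let $N_*$ and $N^*$ be the least and greatest $N_{ab}$. A circle is *regular* if no $\hat\lambda_{ab}^\gamma$ has a zero. By (3.1), regularity is the nonvanishing of a polynomial. So the space of regular circles is open and has finitely many components.

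Let $Z$ be the set of $x$ at which, for some $a\ne b$, either $\omega=\hat\lambda_{ab}|_{T_xS}$ or $\alpha=\hat\lambda_{ab}(x,\cdot)$ vanishes. It is a finite union of great subspheres of codimension at least two, and regular circles avoid it.

Almost every circle through a point $x\notin Z$ is regular. Otherwise $\omega(X,\cdot)\wedge\alpha\wedge X\equiv0$ for some pair $a\neq b$. Taking $X\perp\alpha$ gives $\omega=\alpha\wedge\beta$ with $0\neq\beta\perp\alpha$. Taking $X=\alpha+Y$ with $0\ne Y\perp\alpha,\beta$ then gives a contradiction.

Choose one regular circle in each component. Let $K\subset S\setminus Z$ be a union of closed tubes around them. If $m=1$, then $Z=\emptyset$ and we take $K=S$.

**Lemma 5.1.** *Let $U\subset S\setminus Z$ be open and contain the interior of $K$. Suppose that every regular circle with only finitely many points outside $U$ lies in $U$. Then $U=S\setminus Z$.*

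*Proof.* Let $\gamma_0\subset U$ be regular. Choose a small $r_0$, locally uniformly in $\gamma_0$, such that all circles in its $r_0$-tube are regular. Suppose the open $r$-tube lies in $U$, with $r<r_0$. Each boundary point $x$ lies on a circle contained in that tube except for $\pm x$. So $x\in U$, and it follows that the whole open $r_0$-tube lies in $U$.

Hence the regular circles contained in $U$ form an open and closed set. This set meets every component. ∎

Call a model *good* if $m=1$, or if $\varepsilon=o(N^*)$ uniformly on $S$ and $\varepsilon=o(N_*)$ locally uniformly on $S\setminus Z$.

**Proposition 5.2.** *A subsequence has a good model for which $\varepsilon$ is locally bounded on $S\setminus Z$. Moreover, one can arrange that there is an involution $a\mapsto\bar a$ with $\lambda_{\bar a}=-\lambda_a$ and $P_{\bar a}=\overline{P_a}$.*

*Proof.* Among all subsequences, choose a good model with $m$ maximal. Put $M=\sup_K\varepsilon$.

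**Step 1: normalization.** Minimize $M$ over all $\lambda_1$ if $m=1$, and otherwise over changes of the $\lambda_a$ of size at most $cN_*$. In the second case, (4.1) shows that the minimizing change is $O(M)$ pointwise on $K$. Since $K$ has interior, its norm is $O(M)=o(N_*)$. So the model stays good, and $M$ is now minimal under changes of size $O(M)$.

**Step 2: propagation.** We claim that $\varepsilon=O(M+1)$ locally on $S\setminus Z$. Let $U$ be the open set where this holds, and let $\gamma$ be regular with $\gamma\setminus U$ finite.

For circles near $\gamma$, Lemma 4.1(a) bounds the $C^{1/2}$ seminorm of $d$ by $C\sup d$. So $\sup d\le2\sup_{t\notin I}d$, where $I$ is a sufficiently short neighborhood of the exceptional parameters. Hence $d=O(M+1)$ on all circles close to $\gamma$. Lemma 4.2 gives $\gamma\subset U$, and Lemma 5.1 proves the claim.

It remains to exclude $M\to\infty$. Assume this holds.

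**Step 3: a multivalued limit.** Lemmas 4.1 and 4.3 and (4.4) give, locally on $S\setminus Z$,
$$[\nu]_B+[\nabla e]_B=O(M),\qquad [\nabla P_a]_B=o(1).$$
By Lemma 4.4, $e^o=o(M)$ locally uniformly. For $v=e_{aa}/M$ we have $[\nabla_p,\nabla_q]v=i[e_{pq},v]+O(1)$, where $p,q$ are tangent indices. Pairing with $i\chi^2[v_{pq},v]$ and integrating by parts gives
$$M\int\chi^2\sum_{p,q}|[v_{pq},v]|^2\le C.$$
By Morrey's lemma these commutators tend to zero locally uniformly, and traces of products of components of $v$ are equicontinuous. Thus, up to unitary conjugation, $v$ converges locally uniformly to a commuting family. Its joint spectrum is a continuous field of $k_a$-tuples of 2-forms.

This field is tame. Consider a cluster of multiplicity $\ell$. Evaluate $v$ on a local bivector field that separates the clusters, and let $\Pi\le P_a$ be the corresponding spectral projection. Then $\nabla\Pi$ is bounded in $L^2$, and $[\Pi,e/M]\to0$ uniformly. The forms $\bar\omega_j=\operatorname{tr}(\Pi e)/(\ell M)$ converge to the cluster mean. Since $\nabla\Pi$ is off-diagonal for $\Pi$ and $\operatorname{tr}(\Pi\tau)=0$,
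$$\nabla\bar\omega_j=\operatorname{tr}(\Pi\nu)/(\ell M)+o(1)\quad\text{in }L^2.\tag{5.1}$$
So the mean is closed and $W^{1,2}$. The spread is the limit of $|\Pi e\Pi/M-\bar\omega_j\Pi|$, which is bounded in $W^{1,2}$.

**Step 4: the limit consists of Killing forms.** From now on, sums include the values for all $a$. Let $w\ge0$ be continuous and compactly supported on the space of regular circles, and regard it as a function on $US$.

By (5.1) and weak lower semicontinuity, any weak limit of the measures $w|\nu(X;X,\cdot)|^2/M^2$ dominates the corresponding expression for the means of each local cluster decomposition. Restricting to the sets of fixed multiplicities, it dominates $w\sum|(\nabla_X\omega)(X,\cdot)|^2$. Lemma 4.1(b) therefore gives
$$\int w\sum|(\nabla_X\omega)(X,\cdot)|^2\le\int w\sum|\omega(X,\cdot)|^2.\tag{5.2}$$

Next we show that the limit is bounded near $Z$. On a regular circle, $d/M\to\varphi=(\sum|\omega(\gamma',\cdot)|^2)^{1/2}$. Lemma 4.1(b) gives $\|\varphi'\|\le C(n,k)\|\varphi\|$. So there is $\eta=\eta(n,k)>0$ such that $\sup\varphi\le2\sup_{t\notin I}\varphi$ whenever $I$ has measure at most $\eta$.

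By Fubini's theorem, $Z$ has a neighborhood in which at least half of the circles through any given point spend time at most $\eta$. The limit is bounded outside this neighborhood, and hence everywhere.

Now let $w\uparrow1$ in (5.2). By Lemma 3.1, the limit for each $a$ is a tuple of Killing forms $\mu_{a,l}$.

**Step 5: conclusion.** The forms $\lambda_a+M\mu_{a,l}$ approximate $H$ with error $o(M)$, locally uniformly on $S\setminus Z$. If $\mu_{a,l}$ is independent of $l$ for every $a$, this contradicts Step 1. Otherwise these forms give a good model with larger $m$, which is again a contradiction. So $M$ is bounded.

Finally, $\overline H=-H$. By (4.1) on a ball in $K$, each $a$ has a unique $\bar a$ with $\lambda_a+\lambda_{\bar a}=O(1)$, and $k_{\bar a}=k_a$. Replace $\lambda_a$ by $(\lambda_a-\lambda_{\bar a})/2$. Uniqueness of the nearest point then gives $P_{\bar a}=\overline{P_a}$. ∎

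Fix this model. By Lemmas 4.1 and 4.3, $[\nu]_B$ is locally bounded on $S\setminus Z$. Also $\|\nu_\gamma\|$ and $\|\tilde\tau\|$ are bounded on compact sets of regular circles.

## 6. Exact splitting

**Proposition 6.1.** *If $a\mapsto\bar a$ has more than one orbit, then $E_j$ has reducible holonomy for large $j$.*

Choose signs $s_a=s_{\bar a}$, not all equal, and put $\sigma=\sum s_aP_a$. This is a real involution. Write $T^-=(T-\sigma T\sigma)/2$. We will show that $\sigma$ is exactly parallel near a circle.

**Step 1: nonresonant circles.** Fix a compact set $\mathcal C$ of regular circles. Put $\Xi=\sum\lambda_a\otimes P_a$, with $\lambda_a$ viewed as a constant form on $\mathbb R^{n+1}$. Call $\gamma\in\mathcal C$ *nonresonant* if there are periodic parallel complementary projections $\check P_a$ along it such that:

* $\check P_{\bar a}=\overline{\check P_a}$ and $|\Xi-\sum\lambda_a\otimes\check P_a|\le C$;
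* the spectra of the holonomy on different summands are at distance at least $c$.

We claim that $c$ and $C$ can be chosen, depending on $\mathcal C$, with the following property. In any ball of directions of sufficiently small fixed radius $\theta$ whose circles lie in $\mathcal C$, at least half of the directions are nonresonant for large $j$.

By (4.1) and the bound on $\|\tilde\tau\|$, the tensor $\Xi$ varies by $O(1)$ over one period in a parallel frame. So the holonomy $h(X)$ at $x$ satisfies $[h,\Xi]=O(1)$. By (2.3) and (3.1),
$$h^{-1}dh(Y)=\pm i\pi\sum\lambda_a(x,Y)P_a(x)+O(1).$$
Thus $h(X)\exp(\mp i\pi\sum\lambda_a(x,X)P_a)$ is uniformly Lipschitz. On the ball, $h(X)$ is therefore within $O(\theta)+o(1)$ of $\bigoplus e^{\pm i\pi\lambda_a(x,X)}g_a$, where the unitary blocks $g_a$ do not depend on $X$.

Since $|\lambda_{ab}(x,\cdot)|\to\infty$, each phase $\pi\lambda_{ab}(x,X)$ equidistributes modulo $2\pi$, by the Riemann–Lebesgue lemma. This is uniform by compactness. So for at least half of the directions, the blocks have spectra separated by a constant independent of $\theta$.

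For small $\theta$, the corresponding spectral projections $\check P_a$ of $h$ are within $1/2$ of $P_a$. They are uniformly smooth functions of $h$. Fourier expansion and $|[h^l,\Xi]|\le C|l|$ give $[\check P_b,\Xi]=O(1)$. The $(a,b)$ block of this estimate gives $N_{ab}|P_a\check P_b|\le C$, as required by (4.1). Finally, $\overline{\check P_a}$ and $\check P_{\bar a}$ are nearby spectral projections of $h$, so they coincide.

**Step 2: an estimate on nonresonant circles.** Put $\check\sigma=\sum s_a\check P_a$ and $z=(f-\check\sigma f\check\sigma)/2$. By (2.2), $\|z'\|\le\|z\|$. Take $z^\perp$ at $\sum\lambda_a^\gamma\otimes\check P_a$. Then
$$\sup|z|+\|z'\|\le C\|z^\perp\|.\tag{6.1}$$
Otherwise, compactness in parallel frames yields a nonzero limit with $Q(z)\ge0$ and blocks $z_{ab}=\hat\lambda_{ab}^\gamma\otimes u_{ab}$. Integration by parts gives
$$Q(z)=-\sum\int|\hat\lambda_{ab}^\gamma|^2|u_{ab}'|^2 .$$
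So each $u_{ab}$ is constant. It intertwines holonomies with disjoint spectra, and hence vanishes. This is a contradiction.

We now compare $z$ with $e^-$. Put $w=(\Phi_\gamma-\check\sigma\Phi_\gamma\check\sigma)/2$, which is bounded. Apply (4.1) and (4.2) to $\Phi_\gamma$ and $\check\sigma\Phi_\gamma\check\sigma$. They show that $[\sigma,\check\sigma]$ and the normal part of $w$ are $O(|w|/N_*)$. They also give $|\Psi-\check\sigma\Psi\check\sigma|\le C|w|$, where $\Psi=\sum(\lambda_a^\gamma)'\otimes P_a$.

Since $(\sigma-\check\sigma)(\sigma+\check\sigma)=[\sigma,\check\sigma]$ and $\sigma-\check\sigma=o(1)$, we get $|\sigma-\check\sigma|\le C|w|/N_*$. Hence $z=w+e_\gamma^-+o(1)|w|$. The normal projections defined by $P_a$ and $\check P_a$ differ by $o(1)$, and $f'=\Psi+\nu_\gamma$. Therefore
$$\begin{aligned}|w|&\le2(|z|+|e^-|),\\ |z^\perp-(e^-_\gamma)^\perp|&\le o(1)(|z|+|e^-|),\\ |\nu_\gamma^-|&\le|z'|+C|w|(1+|\nu_\gamma|).\end{aligned}\tag{6.2}$$

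**Step 3: $e^-$ vanishes on $K$.** Put $M=\sup_K|e^-|$, and suppose $M>0$ along a subsequence. Let $U$ be the set where $e^-/M$ is locally bounded, and let $\gamma$ be regular with $\gamma\setminus U$ finite. Let $I$ be a short neighborhood of the exceptional parameters. On nonresonant circles close to $\gamma$, (6.1) and (6.2) give
$$\sup|z|\le C_IM+C\big(|I|^{1/2}+o(1)\big)\sup|z|.$$
Thus $z=O(M)$ if $I$ is short enough. By Step 1, (6.2) and Lemma 4.2, we get $\gamma\subset U$. So $U=S\setminus Z$ by Lemma 5.1.

Now (6.1), (6.2) and Lemma 4.3 give $[\nu^-]_B=O(M)$ locally. Apply (4.3) to the blocks with $s_a\ne s_b$, using $|[A,e]^-|\le2|A||e^-|+2|A^-||e|$ and $|\nabla\sigma|\le C|\tau^-|/N_*$. This gives
$$|\tau^-|+|\nabla(e^-)|\le C\big(|\nu^-|+(1+|\nu|)|e^-|\big).$$
Hence $[\nabla(e^-)]_B=O(M)$. Since $e^-$ is off-diagonal, Lemma 4.4 gives $M=o(M)$. This is absurd, so $e^-=0$ on $K$ for large $j$.

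**Step 4: conclusion.** On nonresonant circles inside $K$, (6.1) and (6.2) now give $z=w=0$. Thus $\sigma=\check\sigma$ is parallel along them. By Step 1, such circles pass through every point of a smaller tube in a set of directions of positive measure. So $\nabla\sigma=0$ on that tube, and Lemma 2.1 finishes the proof. ∎

## 7. The complex case

Suppose the model consists of two forms $\pm\lambda$. Then $J=i(P_1-P_2)$ is an orthogonal complex structure wherever it is defined, and $R=\lambda\otimes J+ie$. We must show that no topology concentrates near $Z$.

**Proposition 7.1.** *For large $j$, the bundle $E_j$ admits a complex structure. If $n\ge4$, infinitely many of the $E_j$ are isomorphic.*

Write $Z=Z_0\cup Z_1$. Here $Z_0$ is the zero set of $\hat\lambda=\hat\lambda_{12}$, and $Z_1=S\cap\ker\hat\lambda$. If $Z_0$ is nonempty, it is a circle at distance $\pi/2$ from $Z_1$.

**Step 1: $\varepsilon$ and $[\nu]_B$ are bounded near $Z_1$.** Let $T$ be the closed $\pi/8$-neighborhood of $Z_1$. Let $T'$ be the complement of the open $s_0$-neighborhood of $Z_0$. Choose $s_0$ so small that at least half of the circles through each point within $s_0$ of $T$ lie in $T'$. Since the model is good, the decomposition $H=\Phi+e$ exists on the $s_0/2$-neighborhood of $T'$.

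Put $M=1+\sup_{T'}\varepsilon$. Let $\Theta^2$ be the supremum of $s^{1-n}\int_{B_s(x)}|\nu|^2$ over $x\in T'$ and $s\le s_0/2$. On a circle in $T'$, apply (4.5) to $f=\Phi_\gamma+e_\gamma$, and estimate $A$ by (4.4) for $H$. This gives
$$\|\nu_\gamma\|^2\le CM^2+CM\int_\gamma|\nu|.$$
For $x\in T$, integrate over the circles in $T'$ that meet $B_s(x)$, as in Lemma 4.3:
$$s^{1-n}\!\int_{B_s(x)}\!|\nu|^2\le CM^2+CM\!\int_{T'}|\nu|\operatorname{dist}(\cdot,\{\pm x\})^{1-n}\le CM^2+CM\Theta.$$
The last inequality follows by summing over dyadic annuli. Balls centered outside $T$ are already controlled, so $\Theta\le CM$.

Thus $\varepsilon$ has $C^{1/2}$ seminorm at most $CM$ near $Z_1$. For any $\eta>0$, all points of $T$ lie within $\eta$ of a fixed compact subset of $S\setminus Z$. Hence $M\le C_\eta+C\eta^{1/2}M$, and $M$ and $\Theta$ are bounded.

If $Z_0=\emptyset$, put $N=|\lambda|$ and $\rho\equiv1$, and go to Step 6. Otherwise, after rotations of $S$,
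$$\lambda=N(dx_0\wedge dx_1+\beta),$$
where $N\to\infty$ and $\beta\to0$ is a constant form in $y=(x_2,\dots,x_n)$. Put
$$\rho=(|y|^2+|\beta|^2)^{1/2},\qquad \mathcal E(r)=1+\sup_{\rho\ge r}\varepsilon .$$
Then $|\lambda|_x$ is comparable to $N\rho(x)$. The function $\mathcal E$ is continuous for small $r$, and it is bounded in $j$ for each fixed $r>0$.

**Step 2: grazing circles.** Fix a small $\eta>0$, and let $r=\rho(x)>0$ be small. We find a ball of directions at $x$, of radius depending only on $\eta$, whose circles satisfy
$$|\lambda^\gamma(t)|\ge c_0N(r+|\sin t|),\qquad \rho(\gamma(t))^2\ge r^2+\tfrac18\sin^2t\ \text{ if }|\sin t|\ge\eta r.\tag{7.1}$$
Here $c_0$ is independent of $\eta$. Moreover $\rho\ge r$ on the central circle, and $\rho\ge r/2$ on all of them.

Rotate so that $x=(x_0,0,y)$ with $x_0>0$. Choose $Y\perp y$ with $|Y|^2=1/2$ and $|\beta(Y,\cdot)|\ge c|\beta|$. The central direction is $X=(0,\pm2^{-1/2},Y)$, with the sign chosen so that $W=\pm y/(\sqrt2x_0)+\beta(Y,\cdot)$ has length at least $cr$.

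The covectors $\lambda(X,\cdot)/(Nr)$ and $\lambda(x,\cdot)/N$ are bounded on $\{x,X\}^\perp$. Evaluate them on
$$|W|^{-1}\big(-\langle y,W\rangle/x_0,\,0,\,W\big)\quad\text{and}\quad(0,\pm2^{-1/2},-Y).$$
In the resulting $2\times2$ matrix, the diagonal entries are bounded away from zero and one off-diagonal entry is $O(r^2)$. So the two covectors are uniformly independent, and remain so for nearby $X$. By (3.1) this gives the first inequality in (7.1).

The remaining assertions follow from
$$\rho(\gamma(t))^2=r^2+(|Y|^2-|y|^2)\sin^2t+2\langle y,Y\rangle\sin t\cos t,$$
where $Y$ now denotes the $y$-component of the direction. We choose the ball so that $|Y|\ge1/2$ and $|\langle y,Y\rangle|\le\eta r/32$.

**Step 3: polynomial growth.** Call $r$ *safe* if $\mathcal E(r)\le c_1Nr$. The small constant $c_1$ is chosen after $\eta$. Any radius larger than a safe radius is safe.

Suppose $r=\rho(x)$ is small and safe, and put $I=\{|\sin t|\le\eta r\}$. Off $I$, the circles of Step 2 satisfy $d\le\mathcal E((1+\theta)r)$ for some $\theta=\theta(\eta)>0$. If $d\le c\Delta_\gamma$ along the whole circle, Lemma 4.1(a) and (7.1) give $\|d'\|\le Cr^{-1/2}\sup d$. We fix $\eta$ so small that this implies
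$$\sup d\le2\mathcal E((1+\theta)r).$$
The hypothesis $d\le c\Delta_\gamma$ holds on the central circle, and for small $c_1$ the conclusion strictly improves it. By continuity it holds on the whole ball of directions.

Lemma 4.2 now gives $\mathcal E(r)\le C\mathcal E((1+\theta)r)$. So there is $\alpha\ge1$ such that
$$\mathcal E(r)\le C(r'/r)^\alpha\mathcal E(r')\qquad(r\text{ safe},\ r\le r'\le1).\tag{7.2}$$

**Step 4: improving the exponent.** Suppose $r=\rho(x)$ is small and $r/4$ is safe. On $B=B_{r/4}(x)$, Lemmas 4.1(b), 4.3 and 4.4, together with (4.4) and (7.2), give
$$[\nu]_B\le Cr^{-1/2}\mathcal E(r),\qquad |e^o(x)|\le C(Nr^3)^{-\vartheta}\mathcal E(r).\tag{7.3}$$
If $r/8$ is safe, we may insert the second bound into Lemma 4.1(b). On the circles of Step 2 this gives
$$\|d'\|\le C\big(1+r^{-1/2}(Nr^3)^{-\vartheta}\big)\mathcal E(r).$$
For fixed $L$ and small $r$, these circles reach $\{\rho\ge Lr\}$ in time $O(Lr)$. Apply Lemma 4.2 at all points with $r\le\rho\le Lr$. We obtain
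$$\mathcal E(r)\le C_2\mathcal E(Lr)+CL\big(r^{1/2}+(Nr^3)^{-\vartheta}\big)\mathcal E(r),$$
with $C_2$ independent of $L$. Choose $L$ with $L^{1/8}\ge2C_2$. Then $\mathcal E(r)\le L^{1/8}\mathcal E(Lr)$ whenever $r/8$ is safe, $r$ is small and $Nr^3$ is large. With (7.2), this gives for every safe $r$
$$\mathcal E(r)\le Cr^{-1/8}\max(1,N^{-1/3}/r)^\alpha .$$

Put $\delta=1/(24\alpha)$ and $r_1=N^{-1/3-\delta}$. For safe $r\ge r_1$ we get
$$\mathcal E(r)\le Cr^{-1/4}=o(Nr).\tag{7.4}$$
By continuity, for large $j$ every $r\ge r_1$ is safe and satisfies (7.4).

**Step 5: the remaining tube is almost flat at its own scale.** Suppose $|\beta|\le10r_1$. We claim that
$$|R|\le CNr_1=o(r_1^{-2})\qquad\text{on }\{|y|\le100r_1\}.\tag{7.5}$$
Take a circle through such a point whose direction has $y$-component of length at least $1/2$. Put $I=\{|\sin t|\le C_3r_1\}$, with $C_3$ large. Off $I$ we have $\rho\ge r_1$ and $|\lambda^\gamma|\ge cN|\sin t|$.

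Integrate (4.5) over the complement of $I$. The boundary terms are $O(N^2r_1)$. By (4.4), the integral of the right side is at most $C\mathcal E(r_1)^2/r_1\le CN^2r_1$. So $Q(f)\ge0$ gives
$$\int_I|f'|^2\le\int_I|f|^2+CN^2r_1.$$
Also $|f|\le CNr_1$ on $\partial I$, and $|I|=O(r_1)$. Hence $|f|\le CNr_1$ on $I$. The directions used determine $R$, which proves (7.5).

**Step 6: a global complex structure.** On $\{\rho\ge8r_1\}$, use radially parallel frames on balls of radius $1/N$. (If $Z_0=\emptyset$, do this on all of $S$.) Their connection forms are $O(1)$. By Step 1, (4.4), (7.3), (7.4) and Morrey's lemma, the oscillation of $J$ in each frame is at most
$$CN^{-1}\big(1+\rho^{-1/4}(N\rho^3)^{-1/2}\big)\le CN^{-1}\rho^{-1/2}.$$
Patch the central values of $J$ by a partition of unity at scale $1/N$, and take the orthogonal factor in the polar decomposition. This gives an orthogonal complex structure $\tilde J$ on $\{\rho\ge10r_1\}$ with
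$$|\nabla\tilde J|+|R-\lambda\otimes\tilde J|\le C\rho^{-1/2}.$$

If this set is not all of $S$, then (7.5) applies. On balls of radius $50r_1$ centered on $\{y=0\}$, radial frames have connection forms $o(1/r_1)$. In each such frame, $\tilde J$ has oscillation $o(1)$ on the connected region $|y|\ge10r_1$. The same patching, now at scale $r_1$, extends $\tilde J$ over $S$. It leaves $\tilde J$ unchanged for $|y|\ge20r_1$, and it gives $|\nabla\tilde J|=o(1/r_1)$ elsewhere. This proves the first assertion of the proposition.

**Step 7: finiteness.** The connection $\nabla-\frac12\tilde J\nabla\tilde J$ is unitary. Its curvature is the $\tilde J$-linear part of $R$ plus $O(|\nabla\tilde J|^2)$. The term $\lambda\otimes\tilde J$ is central. So the induced $PU(k/2)$-connection has bounded curvature if $Z_0=\emptyset$. Otherwise its curvature is at most
$$\frac{C}{|y|+r_1}+o(r_1^{-2})\,\mathbf 1_{\{|y|\le20r_1\}}.$$

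Let $c_j:S^{n-1}\to PU(k/2)$ be the clutching map given by parallel transport between the poles $x_n=\pm1$. If $Z_0=\emptyset$, then $dc_j$ is bounded by (2.3). Otherwise, writing $Y$ for the $y$-component of $X$, formula (2.3) gives
$$|dc_j(X)|\le C\big(1+\big|\log|Y|\big|\big)+o(r_1^{-1})\,\mathbf 1_{\{|Y|\le20r_1\}}.$$

For $n\ge4$, the circle $\{Y=0\}$ has codimension at least two in $S^{n-1}$. Fix a small $s$. Two points at distance at most $s$ can be joined by moving radially into $\{|Y|\ge s\}$ and then following a path of length $O(s)$ there. Their images under $c_j$ are therefore at distance at most $Cs|\log s|+o(1)$.

By the Arzelà–Ascoli argument, a subsequence of $c_j$ converges uniformly, so its terms are eventually homotopic. For $n\ge4$, the map $\pi_{n-1}(U(k/2))\to\pi_{n-1}(PU(k/2))$ is an isomorphism. The corresponding bundles are therefore isomorphic. ∎

## 8. Proofs of Theorems A and C

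Take any sequence of admissible rank $k$ bundles with irreducible holonomy. By Propositions 5.2 and 6.1, a subsequence has a model whose involution has one orbit. There are two cases.

1. We have $m=1$ and $\lambda_1=0$. Then $Z=\emptyset$ and the curvatures are uniformly bounded. By (2.3) the clutching maps are uniformly Lipschitz, so infinitely many of the bundles are isomorphic.
2. The model is $\{\lambda,-\lambda\}$, and Proposition 7.1 applies.

If Theorem C failed, there would be such a sequence with $\sup|R|\to\infty$ and no complex structures. Both cases are then impossible. This proves Theorem C.

For Theorem A we may assume $n\ge4$, since all vector bundles over $S^3$ are trivial. The two cases show that, in each rank, the admissible bundles with irreducible holonomy fall into finitely many isomorphism classes. After rescaling, the normal bundle of a round soul is admissible. It is a direct sum of at most $k$ irreducible parallel subbundles, each of them admissible. This proves Theorem A. ∎

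## References

[BK1] I. Belegradek, V. Kapovitch, *Obstructions to nonnegative curvature and rational homotopy theory*, J. Amer. Math. Soc. 16 (2003).

[BK2] I. Belegradek, V. Kapovitch, *Finiteness theorems for nonnegatively curved vector bundles*, Duke Math. J. 108 (2001), 109–134.

[CG] J. Cheeger, D. Gromoll, *On the structure of complete manifolds of nonnegative curvature*, Ann. of Math. 96 (1972).

[DS] C. De Lellis, E. Spadaro, *Q-valued functions revisited*, Mem. Amer. Math. Soc. 211 (2011).

[F] H. Federer, *Curvature measures*, Trans. Amer. Math. Soc. 93 (1959).

[GA] D. González-Álvaro, *Nonnegative curvature on stable bundles over compact rank one symmetric spaces*, arXiv:1506.03972.

[GM] S. Gallot, D. Meyer, *Opérateur de courbure et laplacien des formes différentielles d'une variété riemannienne*, J. Math. Pures Appl. 54 (1975).

[GT] D. Gromoll, K. Tapp, *Nonnegatively curved metrics on $S^2\times\mathbb R^2$*, arXiv:math/0210159.

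[GW] L. Guijarro, G. Walschap, *The metric projection onto the soul*, Trans. Amer. Math. Soc. 352 (2000).

[GZ] K. Grove, W. Ziller, *Curvature and symmetry of Milnor spheres*, Ann. of Math. 152 (2000), 331–367.

[OW] M. Özaydin, G. Walschap, *Vector bundles with no soul*, Proc. Amer. Math. Soc. 120 (1994).

[R] A. Rigas, *Geodesic spheres as generators of the homotopy groups of O, BO*, J. Differential Geom. 13 (1978).

[S] W. Shen, *Nonnegative curvature on vector bundles over $\mathbb CP^3$ and its blow-up*, arXiv:2609.06659.

[T1] K. Tapp, *Conditions for nonnegative curvature on vector bundles and sphere bundles*, Duke Math. J. 116 (2003), 77–101.

[T2] K. Tapp, *Finiteness theorems for submersions and souls*, Proc. Amer. Math. Soc. 130 (2002).

[T3] K. Tapp, *Rigidity for odd-dimensional souls*, arXiv:1109.5150.

[Ta] C. H. Taubes, *PSL(2;C) connections on 3-manifolds with $L^2$ bounds on curvature*, Camb. J. Math. 1 (2013).
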